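\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\bv}{{\mathbf v}}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\mb}{{\mathsf b}}
\newcommand{\mc}{{\mathsf c}}
\newcommand{\md}{{\mathsf d}}
\DeclareMathOperator{\Dol}{Dol}
\DeclareMathOperator{\Betti}{B}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}

\title[Density of Anosov representations]
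{The Hitchin WKB problem for all loops and the density of Anosov representations in rank $n\geq 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We combine abelianization of large Higgs bundles with the Teichm\"uller flow on the spectral curve to control the monodromy along all loops simultaneously. For every $n\geq 3$ and every closed surface of genus at least $2$, we deduce that Borel Anosov representations have positive lower density, and upper density less than one, in the $\SL_n(\C)$ character variety. In particular, a positive proportion of all representations are discrete and faithful. Over an open cone in the Hitchin base, almost every ray $(E,t\theta)$ enters and leaves the Anosov locus infinitely often.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

This paper concerns the moduli space $\M_{\Dol}$ of $\SL_n(\C)$-Higgs bundles, $n\geq3$, on a compact Riemann surface $X$ of genus $g\geq 2$, and the character variety $\M_{\Betti}$ that non-abelian Hodge theory identifies with it. For $x=(E,\theta)$ we write $tx=(E,t\theta)$, and we denote by $\rho(x)$ the corresponding representation of $\pi_1(X)$. The Hitchin WKB problem of L.~Katzarkov, A.~Noll, P.~Pandit and C.~Simpson~\cite{KNPS} asks how $\rho(tx)(\gamma)$ behaves when the loop $\gamma$ is fixed and $t\to\infty$. The geometry of the representation $\rho(tx)$ depends on the opposite order of limits.

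\smallskip\noindent
\textbf{Uniform Hitchin WKB problem.} For a large but fixed $t$, control the matrices $\rho(tx)(\gamma)$ for all $\gamma$ at once. In particular, decide whether $\rho(tx)$ is discrete, faithful or Anosov.
\smallskip

Let $\cA_k\subset\M_{\Dol}$ be the open set where $\rho(x)$ is $k$-Anosov, and let $\cA=\cA_1\cap\dots\cap\cA_{n-1}$ be the Borel Anosov locus. Let $H=(H_2,\dots,H_n)$ be the Hitchin map. Fix norms on the spaces $H^0(X,K^j)$ and put
$$\M(R)=\{x:\ \|H_j(x)\|\leq R^j\text{ for all }j\}.$$
We denote by $\vol$ the Goldman symplectic volume.

\begin{theorem}\label{thm:main}
For every $n\geq3$, every $X$ of genus $g\geq 2$ and every $1\leq k\leq n-1$,
$$
\liminf_{R\to\infty}\frac{\vol(\cA\cap\M(R))}{\vol(\M(R))}>0,
\qquad
\limsup_{R\to\infty}\frac{\vol(\cA_k\cap\M(R))}{\vol(\M(R))}<1 .
$$
In particular, discrete and faithful representations have positive lower density in $\M_{\Betti}$.
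\end{theorem}

One might expect each ray to be eventually Anosov or eventually non-Anosov. Theorem~\ref{thm:main} comes from the following result, which shows that this is not so.

\begin{theorem}\label{thm:rays}
Let $b_0=(0,\dots,0,q_n)$ be a point of the Hitchin base such that $q_n$ has simple zeros. Then $b_0$ has an open neighbourhood $U$ in the whole Hitchin base with the following property. For every measurable $\cW\subset H^{-1}(U)$ of positive volume there are $c,C>0$ such that:
\begin{enumerate}
\item $\vol\{x\in\cW:tx\in\cA\}\geq c$ for all large $t$;
\item for every $k$ and all large $R$, some $t\in[R/C,R]$ satisfies
$$\vol\{x\in\cW:tx\notin\cA_k\}\geq c.$$
\end{enumerate}
Consequently, for almost every $x\in H^{-1}(U)$, the sets $\{t:tx\in\cA\}$ and $\{t:tx\notin\cA_k\}$ are all unbounded.
\end{theorem}

We do not prove that the ratios in Theorem~\ref{thm:main} converge, nor do we decide whether the non-Anosov representations found here are discrete.

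We now describe the context. Our starting point is the paper of Sz.~Szab\'o~\cite{Sz}, which studies the Hitchin WKB problem in rank $2$ on the five-punctured sphere in order to reach the $P=W$ conjecture. There the periods of the spectral curve govern the moduli of the Betti co-ordinates, and the holonomy of the spectral line bundle governs their phases. The $P=W$ conjecture has since been proved by D.~Maulik and J.~Shen~\cite{MaS} and by T.~Hausel, A.~Mellit, A.~Minets and O.~Schiffmann~\cite{HMMS}. Its geometric form has been proved by P.~Huang and T.~Su~\cite{HS}. These results describe the topology of $\M_{\Betti}$ near infinity. We show that the same phases, examined on a much finer scale, decide the Anosov property.

For a fixed path, WKB asymptotics were obtained by B.~Collier and Q.~Li~\cite{CL} and T.~Mochizuki~\cite{Mo} away from the branch points. Paths through the zeros of a cubic or quartic differential were treated, on the Hitchin section, by J.~Loftin, A.~Tamburelli and M.~Wolf~\cite{LTW} and W.~Ma~\cite{Ma}. In rank $2$, A.~Ott, J.~Swoboda, R.~Wentworth and M.~Wolf~\cite{OSWW} identified the phases asymptotically with bending angles. On the other side, F.~Labourie~\cite{La} proved that the Hitchin section is Borel Anosov. Further Anosov representations have been obtained from Higgs bundles by S.~Filip~\cite{Fi} and by S.~Bronstein, C.~Davalo and Q.~Li~\cite{BDL}, among others. All these families have measure zero, and openness of the Anosov condition does not say how large a neighbourhood of them is Anosov. We know of no earlier positive lower bound for the density of discrete faithful representations when $n\geq3$.

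Our only analytic input is a theorem of Mochizuki and Szab\'o~\cite{MS}. We represent every loop by a geodesic of a polygonal Finsler metric. Along it, transport in $\Lambda^kE$ reduces to a product of explicit $2\times2$ matrices. The two leading WKB exponents can stay tied for a length of order $t$. These ties are described by a translation structure on the spectral curve, moved by the Teichm\"uller flow for time $\log t$. When that translation surface is thick, only boundedly many phases matter, and prescribing them costs a fixed fraction of the Hitchin fibre.

Several ingredients have antecedents. The local flat sections are of the kind introduced by Y.~Sibuya~\cite{Si}; see also~\cite{DW}. The matrices follow the detour rule of D.~Gaiotto, G.~Moore and A.~Neitzke~\cite{GMN}. Polygonal Finsler metrics appear as limits of Hitchin representations in~\cite{Pa,LTW,Re}. The thickness estimate is in the spirit of~\cite{KMS}.

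\section{Basic notions and preparatory results}

The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Volume}

On the smooth locus, $\vol$ is a constant multiple of the volume of Hitchin's hyperk\"ahler metric. It is therefore also a multiple of the Liouville measure of the holomorphic symplectic form of $\M_{\Dol}$. That form has weight one under scaling, so
\begin{equation}\label{eq:scaling}
\vol(t\cW)=t^d\vol(\cW),\qquad \M(R)=R\cdot\M(1),\qquad d=\dim_\C\M_{\Dol}.
\end{equation}
The compact set $\M(1)$ has finite volume, because $\M_{\Betti}$ has symplectic singularities~\cite{BS}.

\subsection{Anosov representations}

For an invertible matrix $A$, let $\gap(A)$ be the ratio of its two largest singular values. By~\cite{KLP,BPS}, a representation $\rho$ is \emph{$k$-Anosov} if and only if
\begin{equation}\label{eq:anosov}
\log\gap(\Lambda^k\rho(\gamma))\geq c|\gamma|-C\qquad\text{for all }\gamma\in\pi_1(X),
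\end{equation}
where $|\gamma|$ is word length. The condition is open, and it implies that $\rho$ is discrete and faithful~\cite{La,GW}.

We index the rows and columns of $2\times2$ matrices by $0,1$. Words are always words without inverses. Call a pair $A,B\in\operatorname{GL}_2(\C)$ \emph{expanding} if there is a finite set of words in $A,B$ such that every unit vector $v$ satisfies $|Gv|^2<\frac14|\det G|$ for one of these words $G$.

\begin{prop}\label{prop:linear}
Write $\C^D=\C^2\oplus\C^{D-2}$.
\begin{enumerate}
\item Given $C_1\geq1$ and $c_1\in(0,1)$, there is $\varepsilon>0$ with the following property. Suppose that each of the invertible matrices $A_1,\dots,A_m$ is within $\varepsilon$ of some $M\oplus0$, where $M$ has entries in $[0,C_1]$, $M_{00}\geq1$ and $|\det M|\leq(1-c_1)M_{00}^2$. Then $\log\gap(A_m\cdots A_1)\geq cm-C$.
\item Given an expanding pair $A,B$, there are $\varepsilon,c>0$ with the following property. Suppose that $A',B'$ are invertible and within $\varepsilon$ of $A\oplus0$, $B\oplus0$. Then there are arbitrarily long words in $A',B'$ with bounded gap, and every word of length $m$ has norm at least $c^m$.
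\end{enumerate}
\end{prop}

\begin{proof}
(1) In the chart $[1:z:z']$ of projective space, $M\oplus0$ acts by $(z,z')\mapsto(f(z),0)$, where $f(z)=(M_{10}+M_{11}z)/(M_{00}+M_{01}z)$. On $[0,\infty)$ we have $f\geq0$ and $|f'|\leq1-c_1$, and also $f(0)\leq C_1$. Hence $f$ preserves $[0,C_1/c_1]$. The matrices $M$ form a compact set. So for small $\varepsilon$, every $A_i$ maps a fixed convex neighbourhood of $[0,C_1/c_1]\times\{0\}$ into itself with Lipschitz constant at most $1-c_1/2$. By the singular value decomposition, a matrix that maps a fixed ball to a set of diameter $a$ has gap at least $c/a$.

(2) For small $\varepsilon$, the matrices $A',B'$ preserve the set of graphs over $\C^2$ of slope at most $\sqrt\varepsilon$. Their inverses preserve the set of graphs over $\C^{D-2}$ of slope at most $\sqrt\varepsilon$, and on those graphs $A',B'$ have norm $O(\sqrt\varepsilon)$. The restriction $g$ of a word to $\C^2$ is therefore a product of $2\times2$ matrices close to $A$ or $B$, and the norm of the word is comparable to $\|g\|$. This gives the norm bound, and it shows that the gap of the word is at most $C\gap(g)$.

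Let $v$ be the unit vector along the longest axis of the image under $g$ of the unit ball. Append a word from the finite set whose perturbed matrix $G$ satisfies $|Gv|^2<\frac12|\det G|$. Then
$$\gap(Gg)\leq\gap(g)\,\frac{(|Gv|+\|G\|/\gap(g))^2}{|\det G|}.$$
The right side is always at most $C\gap(g)$, and it is at most $\gap(g)$ when $\gap(g)$ is large. Iterating gives the required words.
\end{proof}

\subsection{Spectral curves near the cyclic locus, Prym variety}\label{subsec:spectral}

We take the spectral curve $\Sigma_b$ over a point $b$ of the Hitchin base to be the curve of eigenvalues of $-2\theta$. Then $\Sigma=\Sigma_{b_0}$ has an equation $\lambda^n=q$, where $q$ is a multiple of $q_n$. The projection $\pi\colon\Sigma\to X$ is totally ramified over the zero set $Z$ of $q$, and we identify $Z$ with its preimage. Let $\tau$ be the deck transformation with $\tau^*\lambda=\zeta\lambda$, where $\zeta=e^{2\pi i/n}$.

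Unless stated otherwise, lengths refer to the flat metric $|\lambda|$. Its cone angles are $2\pi(n+1)$ on $\Sigma$ and $2\pi(n+1)/n$ on $X$. Theorem~\ref{thm:rays} is invariant under scaling, so we may assume that the discs of radius $10n$ about the points of $Z$ are embedded and disjoint in $X$.

Fix $\delta>0$, sufficiently small in terms of $n$. The constants implied by $O(\delta)$, and positive constants written $c_n$, depend only on $n$. Let $X^\circ$ and $\Sigma^\circ$ be the complements of the open $\delta$-discs about $Z$.

For $b$ near $b_0$ the curve $\Sigma_b$ is smooth. It is identified with $\Sigma$ outside the $\delta/4$-discs, and its part over each $\delta$-disc is a disc. Its tautological form is thus exact over the annuli between radii $\delta/4$ and $\delta$. Cutting off a primitive, we get a closed real $1$-form $\sigma=\sigma_b$ on $\Sigma$ that equals the real part of the tautological form of $\Sigma_b$ on $\Sigma^\circ$, equals $\Re\lambda$ near $Z$, and tends to $\Re\lambda$ as $b\to b_0$. We take $U$ so small that
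$$|\sigma_b-\Re\lambda|\leq\delta\qquad(b\in U).$$

Let $P$ be the group of flat unitary line bundles on $\Sigma$ with trivial norm on $X$. Since $\pi$ is totally ramified, $P$ is a connected torus. Its Lie algebra is $\mathfrak p=\ker\pi_*\subset H^1(\Sigma,\R)$. We use three standard facts about the Hitchin system~\cite{Hi,BNR}: the fibres over $U$ are $P$-torsors, $\vol$ induces Haar measure on them, and $b\mapsto[\sigma_b]\in\mathfrak p$ is a local diffeomorphism. Through this map we regard $U$ as a small ball in $\mathfrak p$.

Every character of $P$ has the form $\chi\mapsto\chi(\gamma)$ with $\gamma\in H_1(\Sigma,\Z)$. We call $\int_\gamma\sigma_b$ its \emph{period}. The period depends only on the character and on $b$.

\subsection{Translation surfaces}

We consider translation structures $(d\xi,d\eta)$ on $\Sigma$ with cone angle $2\pi(n+1)$ at each point of $Z$. Here $\xi$ is the horizontal co-ordinate, and the surface is oriented by $d\xi\wedge d\eta$. Put
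$$g_T(\xi,\eta)=(T\xi,\eta/T),\qquad h_u(\xi,\eta)=(\xi+u\eta,\eta).$$
A surface is \emph{$\kappa$-thick} if all its saddle connections have length at least $\kappa$. It is \emph{periodic} if it is a union of closed vertical cylinders. We use the following results.

\begin{itemize}
\item[(T1)] The $\kappa$-thick surfaces with area in a compact interval form a compact subset of the stratum; see~\cite{KMS}.
\item[(T2)] A given surface has $O(L^2)$ saddle connections of length at most $L$~\cite{Mas}.
\item[(T3)] For every $Y$, the closure of $\SL_2(\R)Y$ contains a periodic surface~\cite{SW}, and the set $\{g_Th_uY:T\geq1,\ 0\leq u\leq1\}$ is dense in this closure~\cite[Theorem~2.10]{EMM}.
\end{itemize}

A path in $\Sigma\setminus Z$ is \emph{ascending} if $\xi$ is non-decreasing and $\eta$ is strictly increasing along it. A \emph{crossing} of such a path is a time, together with a horizontal segment from a point of $Z$ to the position of the path at that time, with no other point of $Z$ on the segment. Its \emph{depth} is the length of the segment. It is \emph{from the left} if $\xi$ increases towards the path, and \emph{from the right} otherwise.

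\begin{prop}\label{prop:crossing}
The following hold uniformly for $\kappa$-thick surfaces of bounded area.
\begin{enumerate}
\item An ascending path of bounded length has at most $C(1+a)$ crossings of depth at most $a$.
\item There is $L_0$ such that every ascending path with $\int d\xi\leq1$ and $\int d\eta\geq L_0$ has a crossing of depth at most $L_0$ from each side.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Cut the path, and the initial segments of length $a$ of the horizontal separatrices, into pieces of length at most $\kappa/4$. A piece of the path meets a piece of a separatrix at most once. Otherwise there would be a loop of length at most $\kappa/2$ with $\int d\eta\neq0$, and tightening it would produce a saddle connection shorter than $\kappa$.

(2) If there is no such crossing from one side, sliding the path to that side sweeps out an immersed rectangle of size $(L_0-1)\times L_0$ without cone points. Its centre is at distance at least $(L_0-1)/2$ from $Z$. By (T1) this is impossible for large $L_0$.
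\end{proof}

\section{Large scale behaviour of the flat connections}

\subsection{Limiting configuration}

Fix $b\in U$. We call a quantity \emph{negligible} if it is $O(e^{-ct})$, with constants that may depend on $b$ but not on the point of $H^{-1}(b)$ or on the path considered.

\begin{theorem}[Mochizuki--Szab\'o {\cite[Sections 1.2.2--1.2.4]{MS}}]\label{thm:MS}
For $x=(E,\theta)\in H^{-1}(b)$, the harmonic metrics of $tx$ converge on $X^\circ$ to a flat metric for which the eigenlines of $\theta$ are orthogonal. The convergence is exponentially fast, with all derivatives, and uniform in $x\in H^{-1}(b)$.
\end{theorem}

The limit presents $E|_{X^\circ}$ as $\pi_*\cL$, where $\cL=\cL_x$ is a flat unitary line bundle on $\Sigma^\circ$ and $\det\pi_*\cL$ is trivial. In~\cite{MS} the limit is characterized by its determinant and by local growth conditions at the branch points. Hence twisting $x$ by $\chi\in P$ replaces $\cL$ by $\cL\otimes\chi$.

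On $X^\circ$, the flat connection of $tx$ differs negligibly from the \emph{abelian connection} $\pi_*(\nabla_{\cL}-t\sigma)$. For $I\subset\Z/n$ put $\sigma_I=\sum_{i\in I}(\tau^i)^*\sigma$. By Duhamel's formula, along a path of bounded length in $X^\circ$ the transports of the two connections on $\Lambda^kE$ differ by
\begin{equation}\label{eq:duhamel}
O(e^{-ct})\exp\Big(t\int\max_{|I|=k}\sigma_I\Big).
\end{equation}

\subsection{Flat sections near a zero}\label{subsec:zero}

Let $p\in Z$. On the universal cover of the punctured disc of radius $10n$ about $p$, write the primitive of $\lambda$ as $z=re^{2\pi i\psi}$. The disc in $\Sigma$ is the quotient by $\psi\mapsto\psi+n+1$, and $\tau$ lifts to $\psi\mapsto\psi+(n+1)/n$. Let $\varphi$ be the primitive of $\sigma$ vanishing at $p$, and let $\be$ be a flat unit section of $\cL$ on the cover.

\begin{prop}\label{prop:stokes}
The monodromy of $\cL$ around $p$ is $(-1)^{n+1}$. For large $t$, the flat connection of $tx$ has flat sections $\bv_j$, $j\in\Z$, on the disc in $X$ such that
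\begin{gather}
\bv_j=e^{t\varphi}\big(\be+O(e^{-ct})\big)\qquad\text{for }\tfrac14\leq r\leq2,\quad j\leq\psi\leq j+1,\label{eq:asymptotic}\\
\bv_{j+n+1}=(-1)^{n+1}\bv_j,\qquad\sum_{i=j}^{j+n}(-1)^i\bv_i=0.\label{eq:relation}
\end{gather}
\end{prop}

\begin{proof}
Let $\bv_j$ be the flat section equal to $e^{t\varphi}\be$ at the point $r=5n$, $\psi=j+\frac12$, where $z=-5n$. Every point of the region in~\eqref{eq:asymptotic} can be reached from there by a path that avoids the $\delta$-disc and satisfies $|\arg dz|\leq\pi/2n$. Indeed, take the straight segment, and bend it through $\pm2i\delta$ if it meets the disc. Along such a path $\sigma$ is the largest of the forms $(\tau^i)^*\sigma$. So~\eqref{eq:duhamel} with $k=1$ gives~\eqref{eq:asymptotic}.

By construction $\bv_{j+n+1}=m\bv_j$, where $m$ is the monodromy of $\be$. There is a linear relation $\sum_{i=0}^na_i\bv_i=0$ with $\max|a_i|=1$. Extend the coefficients by $a_{i+n+1}=a_i/m$, and evaluate at $r=1$, $\psi=j+1$. There both $\bv_j$ and $\bv_{j+1}$ are asymptotic to $e^{t\varphi}\be$, with $\varphi=1+O(\delta)$. For $1\leq i\leq n-1$, formula~\eqref{eq:asymptotic} at the $\tau^i$-translate of this point shows that $\bv_{j+1+i}$ has size $\exp t(\cos(2\pi i/n)+O(\delta))$. Hence $a_j+a_{j+1}$ is negligible for every $j$. This forces $m=(-1)^{n+1}$, and rescaling the $\bv_j$ by factors $1+O(e^{-ct})$ gives~\eqref{eq:relation}.
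\end{proof}

For a point $y$ of the cover with $\frac14\leq r\leq2$, put
\begin{equation}\label{eq:indices}
j_i(y)=\Big\lfloor\psi(y)+\frac{i(n+1)}n\Big\rfloor,\qquad0\leq i\leq n-1.
\end{equation}
These are $n$ out of $n+1$ consecutive integers. By~\eqref{eq:asymptotic}, the vectors $e^{-t\varphi(\tau^iy)}\bv_{j_i(y)}$ form a basis of $E_{\pi(y)}$ that is negligibly far from the orthonormal basis $\be(\tau^iy)$. By~\eqref{eq:relation} and Cramer's rule, there is $\Delta\neq0$ such that
\begin{equation}\label{eq:minors}
\det(\bv_{i_1},\dots,\bv_{i_n})=\Delta\qquad\text{whenever }i_1<\dots<i_n\leq i_1+n.
\end{equation}

\subsection{An origin in the Hitchin fibre}\label{subsec:origin}

Extend $\cL$ flatly to $\Sigma\setminus Z$. Since $|Z|=n(2g-2)$, there is a flat unitary line bundle $\mathcal K$ on $X\setminus Z$ with monodromy $e^{\pi i(n+1)/n}$ around every point of $Z$. The bundle $\det\pi_*\pi^*\mathcal K$ has trivial local monodromy. After twisting $\mathcal K$ by a flat line bundle on $X$, we may assume that it is trivial. Proposition~\ref{prop:stokes} then gives
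$$\cL_x=\pi^*\mathcal K\otimes\chi,\qquad\chi\in P.$$
From now on we identify $H^{-1}(b)$ with $P$ through $x\mapsto\chi$.

\section{Calibrated paths and their transport matrices}

In this section and the next, $k\in\{1,\dots,n-1\}$ is fixed.

\subsection{Calibrated paths}

Put $I_0=\{0,\dots,k-1\}$ and $I_\pm=I_0\pm1$, and define
$$s=\sigma_{I_0},\qquad\nu_\pm=s-\sigma_{I_\pm},\qquad w=e^{\pi i(k-1)/n}\lambda.$$
For a unit vector $v$ on $\Sigma$ with $w(v)=e^{i\vartheta}$, we have
\begin{equation}\label{eq:nu}
\nu_\pm(v)=2\sin\frac{k\pi}n\,\sin\Big(\frac\pi n\pm\vartheta\Big)+O(\delta).
\end{equation}
We call $v$ \emph{calibrated} if $\nu_+(v)\geq0$ and $\nu_-(v)\geq0$, \emph{strictly calibrated} if both numbers are positive, and \emph{null} if it is calibrated but not strictly. Since $n\geq3$, the calibrated vectors form a cone that is within $O(\delta)$ of $|\vartheta|\leq\pi/n$. Comparing with the case $\sigma=\Re\lambda$, we find that calibrated unit vectors satisfy
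\begin{equation}\label{eq:cone}
\Re w\geq\tfrac13,\qquad\nu_++\nu_-\geq c_n,\qquad s-\sigma_I\geq c_n\quad(|I|=k,\ I\neq I_0,I_\pm).
\end{equation}
The $n$ cones over a point of $X\setminus Z$ tile its tangent plane. Let $F$ be the maximum of the $n$ branches of $s$. It is a Finsler metric on $X$, possibly asymmetric, and comparable to $|\lambda|$. A branch of $s$ equals $F$ exactly on its own cone.

We call $b\in U$ \emph{generic} if, for every $k$, the foliations $\ker\nu_\pm$ have no saddle connections, and if no non-trivial character of $P$ has period zero. For generic $b$, choose a base point of $X$ at distance at least $5$ from $Z$ and off the projections of the separatrices of $\ker\nu_\pm$.

\begin{prop}\label{prop:geodesic}
For generic $b$, every non-trivial element of $\pi_1(X)$ is represented by the projection of a piecewise smooth calibrated path in $\Sigma\setminus Z$.
\end{prop}

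\begin{proof}
Let $\alpha$ minimize $F$-length between the corresponding two points of the universal cover of $X$. It is injective, so it meets finitely many cone points.

\emph{Each arc between cone points is calibrated by one branch.} Any two nearby regular points are joined by a short calibrated path: take a straight segment in co-ordinates given by primitives of $\nu_+,\nu_-$ on a suitable branch. The length of this path is the increment of a primitive of that branch of $s$. As $F\geq s$, a minimizer between the two points is calibrated by the same branch. So the claim holds locally.

Consider a compact subarc $\alpha|_{[0,1]}$ without cone points. Let $u_1$ be maximal such that some branch $i$ calibrates $[0,u_1]$, and suppose that $u_1<1$. Then another branch $j$ calibrates a neighbourhood of $u_1$. The maximal interval $[u_0,u_1]$ calibrated by both is a null segment, and $u_0>0$ by the choice of $u_1$. In a flow box around this segment, join $\alpha(u_0-\varepsilon)$ to $\alpha(u_1+\varepsilon)$ by a nearly parallel path along which the difference of the two branches of $s$ has constant sign. This path is calibrated by $i$ or by $j$. Hence so is $\alpha$ on $[u_0-\varepsilon,u_1+\varepsilon]$, contrary to the choice of $u_1$ or of $u_0$. As there are finitely many branches, the claim follows.

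\emph{Straightening.} Lift each arc to a calibrated path in $\Sigma$. Replace it by the homotopic geodesic of the translation structure $(\nu_+,\nu_-)$. Flat geodesics minimize both $\int|\nu_+|$ and $\int|\nu_-|$ in their homotopy class, so the new arc is calibrated and has the same $F$-length. If the resulting path avoids $Z$, we are done. Otherwise, by genericity and the choice of base point, it consists of strictly calibrated segments joined at points of $Z$.

\emph{Passing the cone points.} Near such a point $p$ we have $\sigma=\Re\lambda$. Let $W$ be the primitive of $w$ vanishing at $p$. We may write the incoming and outgoing rays as
$$\arg W=\pi+\vartheta,\qquad\arg W=2\pi a+\vartheta',\qquad|\vartheta|,|\vartheta'|<\pi/n,\quad a\in\Z/(n+1).$$
Suppose that $2\leq a\leq n$. Modulo the cone angle of $X$, the outgoing angle is $2\pi(n+1-a)/n+\vartheta'$. It lies in $(\pi/n,2\pi-\pi/n)$, so it is less than $\pi$ away from the incoming angle. In the Euclidean wedge between the two rays, the two directions of travel lie in the interiors of different cones. Cutting the corner then strictly decreases $F$-length, a contradiction.

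So $a$ is $0$ or $1$. Moving the vertex slightly along the ray $\arg W=\pi/2$ or $\arg W=3\pi/2$, respectively, gives a calibrated path that avoids $p$.
\end{proof}

\subsection{Decomposition into steps}

Let $\alpha$ be a calibrated path in $\Sigma\setminus Z$ of length at least $1$, parameterized by arclength, whose ends are at distance at least $5$ from $Z$. Since $\Re w\geq\frac13$, two times at which $\alpha$ is $\delta$-close to $Z$ differ by at most $6\delta$ or by more than $5$. Choose one time $u$ in each cluster of such times, and call $\alpha|_{[u-1,u+1]}$ a \emph{singular step}. Cut the rest of $\alpha$ into \emph{regular steps} of length between $1$ and $2$. These lie in $\Sigma^\circ$.

Consider a singular step from $y$ to $y'$ near $p\in Z$. Let $W$ and $f_\pm$ be the primitives of $w$ and $\nu_\pm$ vanishing at $p$. Both ends satisfy $\frac14\leq r\leq2$, and
$$\arg W(y)=\pi+\vartheta,\qquad\arg W(y')\in\{\vartheta',\,2\pi+\vartheta'\},\qquad|\vartheta|,|\vartheta'|\leq\frac\pi n+O(\delta).$$
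The \emph{side} $\mu_*$ of the step is $+$ in the first case and $-$ in the second. The step meets $\{\Re W=0\}$ exactly once, within $O(\delta)$ of its middle, at $\arg W=\pi/2$ or $3\pi/2$ respectively. By~\eqref{eq:nu},
\begin{equation}\label{eq:side}
f_{\mu_*}>0>f_{-\mu_*}\qquad\text{at that point.}
\end{equation}
We write $p\to y'$ for the path that goes radially from $p$ to that point and then follows the step. The path $y\to p$ is defined similarly.

\subsection{Transport along a step}

Let $V=\bigotimes_{i=0}^{k-1}(\tau^i)^*\cL$. Taking the wedge product in this order makes $V_y$ a line in $\Lambda^kE_{\pi(y)}$. For $\mu\in\{\pm\}$ put $N_\mu=\Hom(V,(\tau^{\mu})^*V)$, where $\tau^\pm=\tau^{\pm1}$. Then $\C\oplus N_+\oplus N_-$ is an orthogonal summand of $\pi^*\Lambda^kE\otimes V^{-1}$.

Near $p\in Z$, transport of $V$ along the circular arc from $y$ to $\tau^\mu y$ that projects to one turn around $p$ defines a flat unit section of $N_\mu$. We use it to extend $N_\mu$ over $p$ and to identify the fibre there with $\C$. The \emph{weight} of a path $\beta$ in $\Sigma$ is
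$$\wt_\mu(\beta)=\exp\Big(-t\int_\beta\nu_\mu\Big)\cdot(\text{transport of $N_\mu$ along }\beta).$$

For $\cL=\pi^*\mathcal K$, the bundle $N_\mu$ is canonically trivial, and the local sections are the same constant at all points of $Z$. Therefore, for $\cL=\pi^*\mathcal K\otimes\chi$ and a path $\beta$ with both ends in $Z$,
\begin{equation}\label{eq:phase}
\wt_\mu(\beta)=\exp\Big(-t\int_\beta\nu_\mu\Big)\chi(\gamma_\beta),\qquad
\gamma_\beta=\sum_{i=0}^{k-1}\tau^i(\tau^\mu\beta-\beta).
\end{equation}
The character $\chi\mapsto\chi(\gamma_\beta)$ has period $-\int_\beta\nu_\mu$.

The \emph{normalized transport} along a calibrated path is the transport of $\pi^*\Lambda^kE\otimes V^{-1}$, divided by $\exp(t\int s)$. Here $E$ carries the flat connection of $tx$, and $V$ its unitary connection.

\begin{prop}\label{prop:step}
Up to a negligible error, the normalized transport along a step from $y$ to $y'$ has only the following components:
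\begin{itemize}
\item $1\colon\C\to\C$, and $\wt_\mu(\text{step})\colon N_\mu\to N_\mu$ for both signs $\mu$;
\item if the step is singular with side $\mu_*$, also
$$\wt_{\mu_*}(p\to y')\colon\C\to N_{\mu_*},\qquad\wt_{-\mu_*}(y\to p)\colon N_{-\mu_*}\to\C.$$
\end{itemize}
All of them have modulus at most $1$.
\end{prop}

\begin{proof}
The last assertion follows from~\eqref{eq:side}. For a regular step, the rest follows from~\eqref{eq:duhamel} and~\eqref{eq:cone}.

For a singular step, use at $y$ and $y'$ the nearly orthonormal bases given by~\eqref{eq:indices}. It suffices to prove the statement in these bases. Put $\varphi_I=\sum_{i\in I}\varphi\circ\tau^i$. By~\eqref{eq:minors}, the component from the line indexed by $I$ to the line indexed by $J$ is either zero or has modulus
\begin{equation}\label{eq:brackets}
\exp\Big(-t\big[\varphi_I(y)-\varphi_{I_0}(y)\big]-t\big[\varphi_{I_0}(y')-\varphi_J(y')\big]\Big).
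\end{equation}
Up to $O(\delta)$, the two brackets are the integrals of $s-\sigma_I$ and $s-\sigma_J$ over the two halves of the step. Both are thus at least $-O(\delta)$. By~\eqref{eq:cone}, the component is negligible unless $I,J\in\{I_0,I_\pm\}$.

It remains to compute the component from $V_{y_1}$ to $V_{y_2}$, where $y_1\in\{y,\tau^\pm y\}$ and $y_2\in\{y',\tau^\pm y'\}$. Write
$$\arg W(y_1)=(2a_1+1)\pi+\vartheta_1,\qquad\arg W(y_2)=2a_2\pi+\vartheta_2,$$
where applying $\tau^\pm$ changes $a_j$ by $\pm1$ and $\vartheta_j$ by $\pm2\pi/n$. If $|\vartheta_1|\geq2\pi/n$ or $|\vartheta_2|\geq2\pi/n$, then~\eqref{eq:nu} shows that the corresponding bracket in~\eqref{eq:brackets} is at least $c_n$. In that case both the component and its asserted value are negligible.

Assume now that $|\vartheta_1|,|\vartheta_2|<2\pi/n$. Since $\arg W=2\pi\psi+(k-1)\pi/n$, we get
\begin{align*}
j_i(y_1)&=a_1+i+\Big\lfloor\frac12+\frac{\vartheta_1}{2\pi}+\frac{2i-k+1}{2n}\Big\rfloor=a_1+i&&(0\leq i<k),\\
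j_i(y_2)&=a_2+i+\Big\lfloor\frac{\vartheta_2}{2\pi}+\frac{2i-k+1}{2n}\Big\rfloor=a_2+i&&(k\leq i<n).
\end{align*}
In the flat frame of $V$ defined by $\be$, the component is therefore~\eqref{eq:brackets} times
$$\Delta^{-1}\det(\bv_{a_1},\dots,\bv_{a_1+k-1},\bv_{a_2+k},\dots,\bv_{a_2+n-1}).$$
If $a_2-a_1\in\{0,1\}$, this factor is $1$ by~\eqref{eq:minors}. The other values of $a_2-a_1$ that occur are $-2,-1,2,3$. As $n+1\geq4$, none of them is $0$ or $1$ modulo $n+1$. Two of the indices then agree modulo $n+1$, and the factor is $0$. The pairs with $a_2-a_1\in\{0,1\}$ are exactly those listed in the statement.
\end{proof}

\subsection{Reduction to $2\times2$ matrices}\label{subsec:reduction}

Let $y_0,y_1,\dots$ be the ends of the steps of $\alpha$. By~\eqref{eq:cone}, we can choose signs $\mu_m$ such that $\int\nu_{-\mu_m}\geq c_n$ over the arc of length $\frac12$ following $y_m$. The last sign is arbitrary. By Proposition~\ref{prop:step}, the step that starts at $y_m$ is negligible on the orthogonal complement of $\C\oplus N_{\mu_m}$.

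Choose a unit vector in $N_{\mu_m}$ at $y_m$. Multiply the norm on the orthogonal complement by $e^{-ct/2}$, where $c$ is the rate of decay of the errors so far. In the new norms, the normalized transport along the $m$-th step is
\begin{equation}\label{eq:K}
(K_m\oplus0)+\text{negligible},\qquad K_m=\begin{pmatrix}1&\mb_m\\\mc_m&\md_m\end{pmatrix}.
\end{equation}
The entries are zero except in the following cases:
\begin{itemize}
\item $\md_m=\wt_{\mu_m}(\text{step})$ if $\mu_m=\mu_{m-1}$;
\item $\mc_m=\wt_{\mu_m}(p\to y_m)$ if the step is singular with side $\mu_m$;
\item $\mb_m=\wt_{\mu_{m-1}}(y_{m-1}\to p)$ if the step is singular with side $-\mu_{m-1}$.
\end{itemize}
In particular, $\mb_m\mc_m\md_m=0$.

An entry of a product of consecutive matrices $K_m$ is a sum over sequences of indices in $\{0,1\}$. Each maximal stretch of the index $1$ determines a path in $\Sigma$, which we call an \emph{excursion}. Its ends are points of $Z$ or ends of the string of steps. The term attached to a sequence is the product of the weights of its excursions.

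We will use~\eqref{eq:K} on strings of $O(t)$ steps for which $\sum(|\mb_m|+|\mc_m|)$ is bounded. All partial products of the $K_m$ are then bounded. Hence the normalized transport along the string is $(\prod K_m)\oplus0$ up to a negligible error.

\section{Asymptotic behaviour of transport along long paths}

\subsection{Renormalized spectral curves}

Let $Y_t^\mu(b)$ be the translation surface
$$(\Sigma;d\xi,d\eta)=(\Sigma;\,t\nu_\mu,\ t^{-1}\Re w).$$
Thus $Y_t^\mu(b)=g_tY_1^\mu(b)$, and the area stays in a compact subinterval of $(0,\infty)$. Calibrated paths are ascending on it. By~\eqref{eq:side}, a singular step gives one crossing, which is from the left exactly when its side is $\mu$. The corresponding weight $\wt_\mu(p\to y')$ or $\wt_\mu(y\to p)$ has modulus at most $e^{-\text{depth}}$. Conversely, a horizontal segment of bounded length on $Y_t^\mu(b)$ has $|\lambda|$-length $O(1/t)$. So for large $t$, every crossing of bounded depth comes from a singular step.

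Shrink $U$ so that, for each $k$ and $\mu$, the surfaces $Y_1^\mu(b)$ lie in a small period chart. Their periods relative to $Z$ are affine functions of $b\in\mathfrak p$. Put
$$\bu_+=\Big[\Re\frac w{1-\zeta^k}\Big],\qquad\bu_-=\Big[\Re\frac w{\zeta^{k-1}-\zeta^{-1}}\Big]\qquad\text{in }\mathfrak p.$$
Adding $u\bu_\mu$ to $b$ adds $u[\Re w]$ to the relative class of $\nu_\mu$. Hence
\begin{equation}\label{eq:horocycle}
g_Th_uY_t^\mu(b)=Y_{Tt}^\mu(b+ut^{-2}\bu_\mu)
\end{equation}
whenever $b$ and $b+ut^{-2}\bu_\mu$ both lie in $U$.

\begin{prop}\label{prop:thick}
Almost every $b\in U$ is generic. Moreover,
$$\lim_{\kappa\to0}\ \limsup_{t\to\infty}\ \operatorname{Leb}\{b\in U:\ Y_t^\mu(b)\text{ is not $\kappa$-thick}\}=0.$$
\end{prop}

\begin{proof}
Consider a line $b+u\bu_\mu$. A saddle connection of $Y_1^\mu(b)$ with holonomy $(\xi,\eta)$ has holonomy $(t(\xi+u\eta),\eta/t)$ on $Y_t^\mu(b+u\bu_\mu)$. It is vertical for at most one $u$. The condition on characters excludes countably many hyperplanes. This proves the first assertion.

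Suppose that this saddle connection is shorter than $\kappa$ for some $u$ in our bounded range, and that $t$ is large. Then $|\eta|<\kappa t$, and $|\eta|$ is comparable to its length on $Y_1^\mu(b)$. The set of such $u$ has measure at most $2\kappa/(t|\eta|)$. By (T2), the sum of these measures is $O(\kappa^2)$, with a constant depending on the line. Fatou's lemma and dominated convergence over the set of lines finish the proof.
\end{proof}

\subsection{Bohr sets}

A \emph{Bohr set of type $(N,\varepsilon,a)$} with centre $\chi_0$ is a set
$$\{\chi\in P:\ |\chi(\gamma_j)-\chi_0(\gamma_j)|<\varepsilon\ \text{ for }1\leq j\leq N\},$$
where each of the $N$ characters has period at most $a$ in absolute value. Repetitions are allowed. We write $|\cdot|_P$ for the Haar probability measure.

\begin{prop}\label{prop:bohr}
There is $c_0=c_0(N,\varepsilon)>0$ with the following property. Let $b$ be generic, let $S\subset P$ be measurable, and let $C_2>0$. Then, uniformly over Bohr sets $\mathcal B$ of type $(N,\varepsilon,C_2/t)$,
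$$|S\cap\mathcal B|_P\geq c_0|S|_P-o(1)\qquad(t\to\infty).$$
\end{prop}

\begin{proof}
We may assume $\varepsilon<1$. For every integer $l\geq1$, the indicator function of $\mathcal B$ is at least
$$\prod_{j=1}^N\Big(1-\tfrac14|\chi(\gamma_j)-\chi_0(\gamma_j)|^2\Big)^l-\Big(1-\tfrac14\varepsilon^2\Big)^l.$$
As a function of $\chi/\chi_0$, each factor of the product has non-negative Fourier coefficients and mean at least $1/(2l+1)$. So the whole expression has mean at least $c_0=(2l+1)^{-N}-(1-\varepsilon^2/4)^l$. Fix $l$ so large that $c_0>0$.

The sum of the absolute values of the Fourier coefficients is at most $2$, and all characters that occur have period $O(1/t)$. As $b$ is generic, the non-trivial ones leave every finite set as $t\to\infty$. By the Riemann--Lebesgue lemma, their integrals over $S$ tend to zero.
\end{proof}

\subsection{Bohr sets of Anosov representations}

\begin{prop}\label{prop:anosov}
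For every $\kappa>0$ there are $N,\varepsilon,C_2$ with the following property. Let $b$ be generic and $t\geq t_0(b,\kappa)$, and suppose that $Y_t^+(b)$ and $Y_t^-(b)$ are $\kappa$-thick. Then $\rho(tx)$ is $k$-Anosov for all $x$ in some Bohr set of type $(N,\varepsilon,C_2/t)$ with centre $1$.
\end{prop}

\begin{proof}
Represent $\gamma\in\pi_1(X)$ by a calibrated path, using Proposition~\ref{prop:geodesic}. Let $\bar K_m$ be the matrix of the moduli of the entries of $K_m$. Since $\mb_m\mc_m\md_m=0$, we have $|\det\bar K_m|\leq1$. In Steps 1 and 2, the constants are independent of $\gamma$, $b$ and $t$.

\emph{Step 1: blocks.} Let $L_0$ be as in Proposition~\ref{prop:crossing}. Choose $c_1\in(0,\frac12]$ with $(1-c_1)(1+\frac12e^{-2L_0})^2\geq1$. Call a string of steps \emph{contracting} if the product $M$ of its matrices $\bar K_m$ satisfies
$$|\det M|\leq(1-c_1)M_{00}^2.$$
We always have $M_{00}\geq1$. A non-contracting string therefore satisfies
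\begin{equation}\label{eq:noncontracting}
\prod|\det\bar K_m|>\tfrac12,\qquad M_{00}<1+\tfrac12e^{-2L_0}.
\end{equation}
By the second inequality, every excursion in it between two points of $Z$ has weight of modulus less than $\frac12e^{-2L_0}$.

Call a step a \emph{switch} if $\mu_m\neq\mu_{m-1}$. Then $|\det\bar K_m|$ equals $|\mb_m\mc_m|$ for a switch, and $|\md_m|$ for any other step. Two successive switches $m<m'$ would give an excursion of weight $|\mc_m\md_{m+1}\cdots\md_{m'-1}\mb_{m'}|>\frac12$. So a non-contracting string consists of at most one switch and at most two \emph{runs}, along each of which the sign $\mu$ is constant.

View a run on $Y_t^\mu(b)$. By~\eqref{eq:noncontracting}, it has $\int d\xi<\log2$. Suppose that $\int d\eta\geq2L_0$. By Proposition~\ref{prop:crossing}(2), it has a crossing from the left followed by one from the right, both of depth at most $L_0$. The excursion between them has weight at least $\frac12e^{-2L_0}$ in modulus, which is impossible. So the run has bounded length on $Y_t^\mu(b)$, and hence it has $O(t)$ steps. By Proposition~\ref{prop:crossing}(1), the sum of $e^{-\text{depth}/2}$ over its crossings is bounded.

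Now cut the path, from its beginning, into shortest contracting strings, called \emph{blocks}, and a non-contracting remainder. A block without its last step is non-contracting. So every block, and the remainder, has at most $Ct$ steps and satisfies
\begin{equation}\label{eq:sum}
\sum\big(|\mb_m|^{1/2}+|\mc_m|^{1/2}\big)\leq C.
\end{equation}
In particular, the matrices $M$ of the blocks satisfy the hypotheses of Proposition~\ref{prop:linear}(1), with uniform constants.

\emph{Step 2: phases.} Let $R_0$ bound the diameters of $\kappa$-thick surfaces in our range of areas. For each sign $\mu$, consider the paths $\beta$ from $Z$ to $Z$ of length at most $2R_0+1$ on $Y_t^\mu(b)$. By (T1), they represent a bounded number of classes in $H_1(\Sigma,Z;\Z)$. They satisfy $|\int_\beta\nu_\mu|\leq(2R_0+1)/t$. So the conditions $|\chi(\gamma_\beta)-1|<\varepsilon$ define a Bohr set of the required type. It does not depend on $\gamma$.

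Let $\chi$ belong to this set. At each point of $\Sigma$, define a unit vector $\bn_\mu\in N_\mu$ by transporting $1$ from $Z$ along a shortest path on $Y_t^\mu(b)$. By~\eqref{eq:phase}, transport along any path of length at most $1$ on $Y_t^\mu(b)$ carries $\bn_\mu$ to within $\varepsilon$ of $\bn_\mu$. Use these vectors in~\eqref{eq:K}.

Consider a term of modulus $a>0$, with $j$ off-diagonal factors, in the product of the $K_m$ over a block. It has at most $j+1$ excursions. Their total horizontal length is $\log(1/a)$, and their total vertical length is bounded. Its phase is therefore within $C\varepsilon(\log(1/a)+j+1)$ of $1$. Summing over the terms and using~\eqref{eq:sum}, we find
$$\Big\|\prod K_m-M\Big\|\leq C\varepsilon\sum2^ja^{1/2}\leq C\varepsilon\prod\big(1+2|\mb_m|^{1/2}+2|\mc_m|^{1/2}\big)\leq C\varepsilon.$$

\emph{Step 3: conclusion.} Take $\varepsilon$ small, and then $t$ large. By Section~\ref{subsec:reduction}, Proposition~\ref{prop:linear}(1) applies to the normalized transports along the blocks. Now keep $t$ fixed. The length of the path is at least $c|\gamma|-C$, and each block has length $O(t)$. So the number of blocks grows at least linearly in $|\gamma|$. The remainder and the changes of norm at the two ends alter the gap by a factor bounded independently of $\gamma$. This proves~\eqref{eq:anosov}.
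\end{proof}

\subsection{Bohr sets of non-Anosov representations}

For $\omega\in\C$ put
$$J=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad D(\ell)=\diag(1,e^{-\omega\ell}).$$

\begin{prop}\label{prop:expanding}
Given positive numbers $\ell_1,\dots,\ell_m$ and $\ell'_1,\dots,\ell'_{m'}$, there is $\omega$ with $\Re\omega>0$ for which the following pair is expanding:
$$A=JD(\ell_m)\cdots JD(\ell_1),\qquad B=J^\top D(\ell'_{m'})\cdots J^\top D(\ell'_1).$$
\end{prop}

\begin{proof}
For a unit vector $v$, the number $|\det G|/|Gv|^2$ is the spherical derivative of $G$ at $[v]\in\C P^1$. Put $\ell=\sum\ell_j$ and $\ell'=\sum\ell'_j$. For small $\omega$, in the co-ordinate $z=v_1/v_0$,
$$B(z)=e^{-\omega\ell'}z+m'+O(\omega),\qquad\frac1{A(z)}=\frac{e^{\omega\ell}}z+m+O(\omega).$$
So $B$ fixes $\infty$ and $z_B=\frac{m'}{\omega\ell'}(1+O(\omega))$, and it multiplies $z-z_B$ by $e^{-\omega\ell'}$. Likewise $A$ fixes $0$ and $z_A=-\frac{\omega\ell}m(1+O(\omega))$, and it multiplies $\tilde z=z/(z-z_A)$ by $e^{-\omega\ell}$.

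First take $\omega=ia$, with $a>0$ small and $a\ell,a\ell'\notin\pi\Q$. Then
$$\frac{z_A}{z_B}=\frac{a^2\ell\ell'}{mm'}(1+O(a)),\qquad\text{so that}\qquad|\tilde z(z_B)|>1=\tilde z(\infty).$$
Consider the semigroup generated by all multiplications of $z-z_B$, and of $\tilde z$, by non-zero numbers of modulus at most $1$. It can move any $z\neq\infty$ close to $z_B$, and from there exactly to $\infty$. At $\infty$ it has elements with arbitrarily large derivative. By compactness, it has a finite subset such that at every point of $\C P^1$ some element of the subset has spherical derivative greater than $4$.

Now take $\omega=a'+ia$ and let $a'\downarrow0$. The fixed points converge. The positive powers of $e^{-\omega\ell}$, and those of $e^{-\omega\ell'}$, become dense in the unit disc. So for small $a'$, the elements of the finite subset are approximated by words in $A$ and $B$.
\end{proof}

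\begin{prop}\label{prop:nonanosov}
Let $Y_*$ be a periodic surface. There are an open subset $\mathcal O$ of the stratum meeting $\SL_2(\R)Y_*$, and constants $N,\varepsilon,C_2$, with the following property. Let $t\geq t_0(b,Y_*)$, and suppose that $Y_t^+(b)\in\mathcal O$. Then $\rho(tx)$ is not $k$-Anosov for all $x$ in some Bohr set of type $(N,\varepsilon,C_2/t)$.
\end{prop}

\begin{proof}
Choose a vertical saddle connection $\beta_1$ of $Y_*$, oriented upwards. It lies on the boundary of a cylinder on its left and of a cylinder on its right. These two boundaries are closed chains of vertical saddle connections starting with $\beta_1$. Let $\ell_j$ and $\ell'_j$ be their respective lengths, and take $\omega,A,B$ from Proposition~\ref{prop:expanding}.

For a large $T$, let $Y'\in\SL_2(\R)Y_*$ have co-ordinates $(T\xi+\eta\Re\omega,\ \eta/T)$. On $Y'$, a saddle connection of the chains of original length $\ell$ has holonomy $(\ell\Re\omega,\ell/T)$. Let $\mathcal O$ be a small neighbourhood of $Y'$, on which these saddle connections persist. Push each chain very slightly off its cone points, into its cylinder. We obtain two ascending loops.

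At each vertex of its chain, the first loop has a crossing of almost zero depth from the right, and the second has one from the left. To bound the other crossings, apply $g_T^{-1}$, which brings $\mathcal O$ close to $Y_*$. There the other crossings have depth bounded below, and Proposition~\ref{prop:crossing}(1) applies with constants independent of $T$. Hence, on surfaces in $\mathcal O$, the sum of $e^{-\text{depth}}$ over the other crossings tends to $0$ as $T\to\infty$.

Suppose that $Y_t^+(b)\in\mathcal O$ and that $t$ is large. Along both loops we have $\Re w>0$ and $0<\nu_+/\Re w=O(t^{-2})$. So the loops are calibrated, they have length $O(t)$, and we may take all $\mu_m=+$. Base both at the point of $\beta_1$ at $|\lambda|$-distance $6$ from its initial point. Trivialize $N_+$ there by transport from that initial point.

Define $\chi_0\in P$ by $\chi_0(\gamma)=\exp\big(i(T/t)\Im\omega\int_\gamma\bu_+\big)$. Consider the Bohr set defined by $|\chi(\gamma_\beta)-\chi_0(\gamma_\beta)|<\varepsilon$, where $\beta$ runs over the saddle connections of the two chains. The periods of these characters are $O(1/t)$. Since $\int_{\gamma_\beta}\bu_+=-\int_\beta\Re w$, formula~\eqref{eq:phase} shows that on this set $\wt_+(\beta)$ is close to $e^{-\omega\ell}$, where $\ell$ is the original length of $\beta$.

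For a singular step at a vertex, $K_m$ is $J$ or $J^\top$, multiplied on either side by the diagonal matrices of the weights of $y_{m-1}\to p$ and $p\to y_m$. The off-diagonal entries of the other steps have a small sum. Thus the products of the $K_m$ along the two loops are as close as we wish to $A$ and $B$, provided that $T$ is large, then $\mathcal O$ and $\varepsilon$ are small, and finally $t$ is large.

By Section~\ref{subsec:reduction}, Proposition~\ref{prop:linear}(2) applies to the two normalized transports. It gives arbitrarily long words $\gamma$ in the projections of the two loops for which $\gap(\Lambda^k\rho(\gamma))$ is bounded. Each letter was normalized by a factor of at least $e^t$. For large $t$, the norms $\|\Lambda^k\rho(\gamma)\|$ therefore tend to infinity, and so $|\gamma|\to\infty$. Hence~\eqref{eq:anosov} fails.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:rays}}

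\subsection{Proof of Theorem~\ref{thm:rays}}

Put $\cW_b=\cW\cap H^{-1}(b)$. Let $\varpi\in L^1(U)$ be the density of the image of $\vol|_{\cW}$ under $H$. It equals $|\cW_b|_P$ times a smooth positive function. Let $G_t\subset U$ be the set where $Y_t^\mu(b)$ is $\kappa$-thick for both signs and all $k$. By Proposition~\ref{prop:thick}, we can fix $\kappa$ such that
\begin{equation}\label{eq:half}
\int_{G_t}\varpi\geq\tfrac12\vol(\cW)\qquad\text{for all large }t.
\end{equation}

(1) The $n-1$ Bohr sets provided by Proposition~\ref{prop:anosov} all have centre $1$. Their intersection therefore contains a Bohr set of type $(N,\varepsilon,C_2/t)$, with constants independent of $b$ and $t$. By Proposition~\ref{prop:bohr}, every generic $b$ satisfies
$$|\{x\in\cW_b:tx\in\cA\}|_P\geq c_0|\cW_b|_P\,\mathbf 1_{G_t}(b)-o(1).$$
Dominated convergence and~\eqref{eq:half} give the assertion.

(2) Fix $k$. By (T1), the surfaces $Y_t^+(b)$ with $b\in G_t$ lie in a fixed compact set $\mathcal Y$. By (T3), every $Y\in\mathcal Y$ has a translate $g_Th_uY$, with $T\geq1$, in one of the open sets given by Proposition~\ref{prop:nonanosov}. So $\mathcal Y$ is covered by finitely many sets $(g_{T_j}h_{u_j})^{-1}\mathcal O_j$. For each large $t$, one of them contains $Y_t^+(b)$ for a set of $b$ of $\varpi$-measure at least $c$.

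Translating this set by $u_jt^{-2}\bu_+$ changes its $\varpi$-measure by $o(1)$, because translation is continuous in $L^1$. By~\eqref{eq:horocycle}, the set
$$\{b\in U:\ Y_{T_jt}^+(b)\in\mathcal O_j\}$$
thus has $\varpi$-measure at least $c/2$. As in part (1), Propositions~\ref{prop:nonanosov} and~\ref{prop:bohr} now show that $\vol\{x\in\cW:T_jtx\notin\cA_k\}$ is bounded below. This proves the assertion, with $C=\max T_j$ and $t=R/C$.

Finally, fix $t_1$. By (1), the set of $x\in H^{-1}(U)$ with $tx\notin\cA$ for all $t\geq t_1$ cannot have positive volume. By (2), neither can the set of $x$ with $tx\in\cA_k$ for all $t\geq t_1$. Letting $t_1$ run over the integers gives the last assertion. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

Choose $b_0$ and $U$ as in Theorem~\ref{thm:rays}, scaled so that $\cW=H^{-1}(U)$ lies in $\M(1)$. By~\eqref{eq:scaling} and Theorem~\ref{thm:rays}(1),
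$$\vol(\cA\cap\M(R))\geq R^d\vol\{x\in\cW:Rx\in\cA\}\geq cR^d$$
for all large $R$. With $t\in[R/C,R]$ as in Theorem~\ref{thm:rays}(2), we also have
$$\vol(\M(R)\setminus\cA_k)\geq t^d\vol\{x\in\cW:tx\notin\cA_k\}\geq cC^{-d}R^d.$$
Since $\vol(\M(R))=R^d\vol(\M(1))$ is finite, both inequalities of the theorem follow. \qed

\end{document}
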